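\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ol}{\overline}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\step}[1]{\medskip\noindent{\it #1}\smallskip\par\noindent}
\DeclareMathOperator{\Div}{div}

\title[Fractional power nonlinearities and measurable coefficients]{The anisotropic Calder\'on problem with a fractional power nonlinearity and bounded measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
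We consider the equation $-\Div(A\nabla u)+q|u|^{r-1}u=0$, where $r>1$ is not an integer, on a compact manifold of any dimension $n\geq 2$. The anisotropic conductivity $A$ and the positive coefficient $q$ are only bounded and measurable. For $A$ in a dense $G_\delta$ set for the $L^\infty$ norm, and for every $q$, we prove that the power needed to maintain small positive voltages on an arbitrarily small part of the boundary determines the manifold, $A$ and $q$ up to a bi-Lipschitz change of variables. The competing medium is an arbitrary bounded measurable one. The set contains all Lipschitz conductivities, and all conductivities when $n=2$. Every bounded measurable conductivity is covered once a generic linear absorption is added. The generic results do not use unique continuation, which can fail for such coefficients.

\medskip
\noindent{\bf Keywords.} Anisotropic Calder\'on problem, bounded measurable coefficients, semilinear elliptic equations, partial data, harmonic measure, generic uniqueness.
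\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Calder\'on \cite{Cal80} asked whether a bounded measurable conductivity is determined by the power needed to maintain given voltages on the boundary. We study the anisotropic form of this question, at the regularity in which it was posed, for a medium with absorption of fractional power type. Throughout, $r>1$ is not an integer.

Let $M$ be a compact connected smooth manifold with boundary, of dimension $n\geq 2$. An auxiliary smooth Riemannian metric is fixed to define $dx$, $\nabla$ and the distance $d$. A \emph{conductivity} is a measurable field $A$ of symmetric endomorphisms of $TM$, and an \emph{absorption coefficient} is a measurable function $q$, such that for some $K\geq 1$
\[
K^{-1}|\xi|^2\leq A\xi\cdot\xi\leq K|\xi|^2,\qquad K^{-1}\leq q\leq K\qquad\text{a.e.}
\]
Let $\Gamma\subset\p M$ be a nonempty compact smooth submanifold of dimension $n-1$, possibly with boundary. It may be all of $\p M$, or an arbitrarily small closed disc. The rest of the boundary is insulated. For a Lipschitz function $f$ on $\Gamma$, the problem
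\begin{equation}\label{main}
\begin{cases}
-\Div(A\nabla u)+q|u|^{r-1}u=0&\text{in }M,\\
u=f&\text{on }\Gamma,\\
A\nabla u\cdot\nu=0&\text{on }\p M\setminus\Gamma
\end{cases}
\end{equation}
has a unique bounded weak solution $u_f$. The measurement is the \emph{power}
\[
Q(f)=\int_M\big(A\nabla u_f\cdot\nabla u_f+q|u_f|^{r+1}\big)\,dx .
\]
This number is the pairing of $f$ with the current $A\nabla u_f\cdot\nu|_\Gamma$, so it is determined by the Dirichlet-to-Neumann map on $\Gamma$. If $\Psi$ is a bi-Lipschitz homeomorphism equal to the identity on $\Gamma$, then $Q$ is unchanged when $A$ and $q$ are replaced by
\[
\Psi_*A=\frac{D\Psi\,A\,D\Psi^T}{|\det D\Psi|}\circ\Psi^{-1},\qquad
\Psi_*q=\frac{q}{|\det D\Psi|}\circ\Psi^{-1}.
\]

\medskip
\noindent$\bullet$ \textbf{Inverse Problem 1:} Recover $(M,A,q)$ from $Q$, up to such a map $\Psi$.
\medskip

For the linear equation, bounded measurable conductivities are understood in the plane \cite{AP06,ALP05}. When $n\geq 3$, the uniqueness theorems known to us all require some regularity. Scalar conductivities are treated in \cite{SU87} if they are smooth and in \cite{CR16} if they are Lipschitz, and the preprints \cite{CJLT26,Hol26} reach $W^{1,n}$ and certain H\"older classes. The anisotropic problem was solved for real-analytic metrics in \cite{LU01}; see also \cite{LLS20,CLLT26}. A solution for smooth metrics has been announced in \cite{OAI26}. Below Lipschitz regularity there is a basic obstacle. Unique continuation, and with it Runge approximation, fails for some H\"older continuous anisotropic coefficients \cite{Mil74}. This failure produces counterexamples to the linear problem with partial data \cite{DKN20}.

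It was found in \cite{FO20,LLLS21} that a power type nonlinearity can make an elliptic inverse problem easier than its linear counterpart. Liimatainen, Lin, Salo and Tyni \cite{LLST22} extended this to fractional powers. They recover $q$ in Euclidean domains and on transversally anisotropic manifolds, and they recover both the metric and $q$ on surfaces. They also ask what can be done with nonnegative Dirichlet data. General smooth metrics are determined in \cite{CFO22} for special nonlinearities such as $u\sin u$. One scalar output per input suffices in \cite{ST22}, and rough nonlinear terms are treated in \cite{JNS25}. In these works the principal part of the equation is smooth.

Our hypothesis concerns only the linear equation. Let $v_f$ be the solution of \eqref{main} with $q=0$. We call such functions \emph{harmonic}.

\begin{defi}
The conductivity $A$ is \emph{separating} if for any four distinct points $x_1,\dots,x_4\in M\setminus\Gamma$ and any $a_1,\dots,a_4\in\R$ there is a Lipschitz function $f$ on $\Gamma$ with $v_f(x_i)=a_i$ for all $i$.
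\end{defi}

When two manifolds are compared, $\Gamma$ is smoothly identified with a subset of both boundaries. Nothing else is assumed about their topology.

\begin{thm}[Global uniqueness]\label{T1}
For $j=1,2$, let $A_j$ be a conductivity and $q_j$ an absorption coefficient on $M_j$, and let $Q_j$ be the corresponding power. Assume that $A_1$ is separating. If
\begin{equation}\label{data}
Q_1(f)=Q_2(f)\quad\text{for all $f>0$ with sufficiently small Lipschitz norm,}
\end{equation}
then there is a bi-Lipschitz homeomorphism $\Psi:M_2\to M_1$, equal to the identity on $\Gamma$, such that
\[
\Psi_*A_2=A_1,\qquad \Psi_*q_2=q_1 .
\]
\end{thm}

The second conductivity is arbitrary. Thus the conclusion has content even when $A_1$ is Euclidean: apart from changes of variables, no bounded measurable medium imitates the homogeneous one. The next theorem shows that the hypothesis on $A_1$ holds generically, for a reason unrelated to regularity.

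\begin{thm}[Separating conductivities]\label{T2}
Let $M$ and $\Gamma$ be as above.
\begin{itemize}
\item[(1)] The separating conductivities form a dense $G_\delta$ subset of the set of all conductivities, for the $L^\infty$ norm. More precisely, for every conductivity $A$ there are positive continuous functions $c$, arbitrarily close to $1$ in the uniform norm, such that $c^2A$ is separating.
\item[(2)] Every Lipschitz conductivity is separating. If $n=2$, every conductivity is separating.
\end{itemize}
\end{thm}

By (1), separating conductivities are also generic among scalar conductivities and among continuous ones. Theorems \ref{T1} and \ref{T2} together solve Inverse Problem 1 for generic bounded measurable conductivities in all dimensions. For $n\geq 3$ we know of no comparable result, linear or nonlinear.

We briefly describe the proofs. For $f>0$ and $\tau\to0$, the power $Q(\tau f)$ has an expansion whose first three nonlinear terms give
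\[
\int v^{r+1}\,dm,\qquad \int v^r\,G(v^r)\,dm,\qquad \int v^{r-1}\big(G(v^r)\big)^2\,dm .
\]
Here $v=v_f$, $dm=q\,dx$, and $G$ is the Green operator. Since $r$ is fractional, the first term determines all moments of harmonic functions. This is the mechanism of the equimeasurability theorem of Plotkin and Rudin \cite{Plo74,Rud76}. Combined with the Poisson embedding of Lassas, Liimatainen and Salo \cite{LLS20}, it gives a measure preserving continuous surjection $\Psi:M_2\to M_1$.

In the smooth case one would now read off the coefficients from the jets of harmonic functions. Here there are no jets and no Runge approximation, and $\Psi$ is not known to be injective. We use the other two terms instead. The second is a transform over the chords of the Poisson embedding, and it shows that $G_1$ is a compression of $G_2$. The third upgrades this to an intertwining relation. Then $\Psi$ is open with finite fibres, and a theorem of \v{C}ernavski\u{\i} and V\"ais\"al\"a forces it to be a homeomorphism.

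To prove Theorem \ref{T2}(1) we add a potential that is very large outside many disjoint tubes, return to small potentials by analyticity, and apply a dimension count.

We next turn to scalar conductivities in a Euclidean domain.

\medskip
\noindent$\bullet$ \textbf{Inverse Problem 2:} Recover a bounded measurable scalar conductivity from $Q$, with no change of variables.
\medskip

\begin{thm}[Scalar conductivities]\label{T3}
Let $\Omega\subset\R^n$, $n\geq 2$, be a bounded connected domain with smooth boundary. Let $M_1=M_2=\ol\Omega$ and $A_j=\gamma_jI$, and assume that $A_1$ is separating. If \eqref{data} holds, then $\gamma_1=\gamma_2$ and $q_1=q_2$ a.e.
\end{thm}

The genericity can be moved from the conductivity to a lower order term. For $0\leq V\in L^\infty(M)$, consider
\begin{equation}\label{mainV}
-\Div(A\nabla u)+Vu+q|u|^{r-1}u=0
\end{equation}
with the boundary conditions of \eqref{main}. The power now includes the term $\int_M Vu_f^2\,dx$. Let $c$ be the solution of \eqref{mainV} with $q=0$ and $f=1$. Write $C_+(M)$ for the set of strictly positive continuous functions, with the uniform norm.

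\begin{thm}[Every conductivity, generic potential]\label{T4}
For every conductivity $A_1$ on $M_1$ there is a dense $G_\delta$ set $\mathcal R\subset C_+(M_1)$ with the following property. Let $V_1\in\mathcal R$, let $q_1$ and $(M_2,A_2,V_2,q_2)$ be arbitrary, and assume that the powers for \eqref{mainV} satisfy \eqref{data}.
\begin{itemize}
\item[(1)] There is a bi-Lipschitz homeomorphism $\Psi:M_2\to M_1$, equal to the identity on $\Gamma$, with $\Psi_*(c_2^2A_2)=c_1^2A_1$ and $\Psi_*(c_2^{r+1}q_2)=c_1^{r+1}q_1$.
\item[(2)] If $M_1=M_2=\ol\Omega\subset\R^n$, $A_j=\gamma_jI$ and $q_1=q_2$, then $\gamma_1=\gamma_2$ and $V_1=V_2$ a.e.
\end{itemize}
\end{thm}

\begin{rmk}
When $n\geq 3$, we do not know whether the separation hypothesis can be dropped from Theorem \ref{T1}. Our results say nothing about the linear inverse problem. Unlike \cite{LLST22}, we take $q$ to have a fixed sign, and the inaccessible boundary is insulated rather than grounded. On the other hand, only positive Dirichlet data are used.
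\end{rmk}

Section \ref{S2} contains the direct problem and the integral identities. Theorem \ref{T1} is proved in Section \ref{S3}, Theorem \ref{T2} in Section \ref{S4}, and Theorems \ref{T3} and \ref{T4} in Section \ref{S5}.

\section{Preliminaries}\label{S2}

We write $M^\circ$ for the interior of $M$ and $\Gamma^\circ$ for the interior of $\Gamma$ in $\p M$. We put $M'=M\setminus\Gamma$, so that $M'$ contains the insulated part of the boundary. Let
\[
dm=q\,dx,\qquad \E(u,w)=\int_MA\nabla u\cdot\nabla w\,dx,\qquad H=\{u\in H^1(M):u|_\Gamma=0\}.
\]
The form $\E$ is coercive on $H$. The harmonic function $v_f$ has trace $f$ on $\Gamma$ and satisfies $\E(v_f,\psi)=0$ for all $\psi\in H$. In particular $v_1=1$. The Green operator $G:L^2(m)\to H$ is defined by
\[
\E(G\phi,\psi)=\int_M\phi\psi\,dm,\qquad\psi\in H.
\]
It is self-adjoint on $L^2(m)$. Put $g(t)=t^{2-n}$ if $n\geq 3$, and $g(t)=\log(2+1/t)$ if $n=2$.

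\subsection{Well-posedness}

Even reflection turns the mixed problem into a Dirichlet problem in the complement of $\Gamma$ in the double of $M$. The reflected coefficients are bounded and measurable, and every point of $\Gamma$ satisfies the Wiener criterion. The following facts are therefore part of the De Giorgi--Nash--Moser theory; see \cite{LSW63} and \cite[Chapter 8]{GT01}.

\begin{itemize}
\item[(F1)] We have $v_f\in C(M)$ and $v_f(x)=\int_\Gamma f\,d\omega^x$, where $\omega^x$ is a probability measure. It depends continuously on $x\in M$ in the weak topology, and $\omega^z=\delta_z$ for $z\in\Gamma$.
\item[(F2)] On each compact set $S\subset M'$,
\[
\norm{v_f}_{C^\alpha(S)}\leq C\norm{v_f}_{L^2(M)},\qquad \norm{G\phi}_{C^\alpha(S)}\leq C\norm{\phi}_{L^\infty(M)}.
\]
The constants $\alpha>0$ and $C$ depend on the coefficients only through $K$. Local H\"older estimates and Harnack's inequality hold in $M'$, also in the presence of a bounded potential.
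\item[(F3)] The operator $G:L^\infty(M)\to C(M)$ is bounded, and $G\phi(x)=\int_M G(x,y)\phi(y)\,dm(y)$ for $x\in M'$. The kernel is symmetric, positive, and continuous off the diagonal of $M'\times M'$. It satisfies $G(x,y)\leq Cg(d(x,y))$. For each $x\in M'$ there is $c_x>0$ such that $G(x,y)\geq c_xg(d(x,y))$ for $y$ near $x$.
\item[(F4)] For $x\in M'$, the function $G(x,\cdot)$ is of class $H^1$ outside any neighbourhood of $x$ and has zero trace on $\Gamma$. If $\phi$ is Lipschitz on $M$ and vanishes near $x$, then $\E(G(x,\cdot),\phi)=-\int_\Gamma\phi\,d\omega^x$.
\end{itemize}

Thus $A$ is separating exactly when the harmonic measures $\omega^x$ of any four distinct points of $M'$ are linearly independent.

\begin{lem}\label{atoms}
If $x\in M'$, then $\omega^x$ has no atoms. If $A$ is separating, then the harmonic measures of any four distinct points of $M$ are linearly independent.
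\end{lem}

\begin{proof}
Let $z\in\Gamma$. Since $n\geq 2$, there are Lipschitz functions $f_k\geq 0$ on $M$ with $f_k(z)=1$ and $\norm{f_k}_{H^1}\to 0$. Then $v_{f_k}\to 0$ in $H^1(M)$, and (F2) gives $\omega^x(\{z\})\leq v_{f_k}(x)\to0$. In a linear relation between harmonic measures, the points of $\Gamma$ contribute the atomic part and the other points contribute the nonatomic part. Both parts must vanish, and the second claim follows.
\end{proof}

For $0\leq V\in L^\infty(M)$, put $\E_V(u,w)=\E(u,w)+\int_MVuw\,dx$. The strictly convex functional
\[
\frac12\E_V(u,u)+\frac1{r+1}\int_M|u|^{r+1}\,dm
\]
has a unique minimizer among the functions in $H^1(M)$ with trace $f$ on $\Gamma$. By truncation, the minimizer is bounded by $\max|f|$. It is a weak solution of \eqref{mainV}, and by monotonicity it is the only bounded one.

Let $v_f^V$ denote the solution of the linear problem with potential $V$. Let $G_V$ be its Green operator with respect to $dx$, so that $\E_V(G_V\phi,\psi)=\int\phi\psi\,dx$ for $\psi\in H$. The maximum principle gives $|G_V\phi|\leq G_0|\phi|$, and
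\begin{equation}\label{vV}
v_f^V=v_f-G_0(Vv_f^V),\qquad |v_f^V|\leq\max|f|.
\end{equation}
The potential can be removed by the usual Liouville transformation.

\begin{lem}\label{gauge}
Let $c=v_1^V$. Then $c$ is continuous, $0<c\leq1$, and $1-c\leq C\norm{V}_{L^\infty}$. Moreover:
\begin{itemize}
\item[(a)] $v_f^V/c$ is the harmonic function for $c^2A$ with boundary value $f$.
\item[(b)] The kernel of $G_V$ is $c(x)c(y)$ times the Green kernel of $c^2A$.
\item[(c)] The powers for $(A,V,q)$ and for $(c^2A,0,c^{r+1}q)$ differ by a function of $f$ that is homogeneous of degree two.
\end{itemize}
\end{lem}

\begin{proof}
The first assertions follow from \eqref{vV}, the maximum principle and Harnack's inequality. Multiplication by $c$ is a bijection of $H\cap L^\infty$. For $u,\psi\in H^1\cap L^\infty$, the product rule gives
\[
\E_V(cu,c\psi)=\int_Mc^2A\nabla u\cdot\nabla\psi\,dx+\E_V(c,cu\psi).
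\]
The last term vanishes if $\psi\in H$. This proves (a) and (b). It also shows that $\tilde u=u_f/c$ solves \eqref{main} with coefficients $c^2A$ and $c^{r+1}q$. Taking $u=\psi=\tilde u$, we see that the two powers differ by $\E_V(c,c\tilde u^2)=\E_V(c,v_{f^2})$. This proves (c).
\end{proof}

\subsection{Integral identities}

We return to the case $V=0$.

\begin{prop}[Expansion of the power]\label{expansion}
Let $f>0$ be Lipschitz, $v=v_f$ and $\lambda=\tau^{r-1}$. As $\tau\to0^+$,
\[
\tau^{-2}Q(\tau f)=\E(v,v)+\lambda I_1(f)-r\lambda^2I_2(f)+\frac{r(3r-1)}2\lambda^3I_3(f)+O(\lambda^4),
\]
where
\[
I_1(f)=\int_Mv^{r+1}\,dm,\quad I_2(f)=\int_Mv^rG(v^r)\,dm,\quad I_3(f)=\int_Mv^{r-1}\big(G(v^r)\big)^2\,dm .
\]
\end{prop}

\begin{proof}
We have $v\geq\min f>0$. By (F3) and the implicit function theorem in $C(M)$, the equation $U=v-\lambda G(U^r)$ has a positive solution near $v$ that depends smoothly on small $\lambda$. By uniqueness, $u_{\tau f}=\tau U$. Since $U-v\in H$,
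\[
\E(U,v)=\E(v,v),\qquad \E(U,U-v)=-\lambda\int_MU^r(U-v)\,dm .
\]
Therefore
\[
\tau^{-2}Q(\tau f)=\E(U,U)+\lambda\int_MU^{r+1}\,dm=\E(v,v)+\lambda\int_MU^rv\,dm .
\]
Put $w=G(v^r)$. Then $U=v-\lambda w+r\lambda^2G(v^{r-1}w)+O(\lambda^3)$, and so
\[
U^rv=v^{r+1}-r\lambda v^rw+\lambda^2\Big(r^2v^rG(v^{r-1}w)+\frac{r(r-1)}2v^{r-1}w^2\Big)+O(\lambda^3).
\]
It remains to integrate and to use $\int v^rG(v^{r-1}w)\,dm=\int v^{r-1}w^2\,dm$.
\end{proof}

Let $\PP$ be the compact convex set of probability measures on $\Gamma$, with the weak topology. The Poisson embedding is the continuous map
\[
\Phi:M\to\PP,\qquad \Phi(x)=\omega^x .
\]
It need not be injective in general, but it is injective if $A$ is separating. A \emph{cylinder function} on $\PP$ has the form
\[
\mu\mapsto\psi\Big(\int f_1\,d\mu,\dots,\int f_N\,d\mu\Big),
\]
where $\psi\in C^\infty(\R^N)$ and the $f_i$ are Lipschitz. By the Stone--Weierstrass theorem, those with polynomial $\psi$ are already dense in $C(\PP)$. We will use several times that the powers $(\xi\cdot z)^k$, with $\xi\in\R^N$ and $k\geq0$, span all polynomials on $\R^N$.

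The next proposition inverts the term $I_2$. Its proof starts from a formula for Dirichlet averages in the sense of Carlson \cite{Car77}.

\begin{prop}[Injectivity of the chord transform]\label{chord}
Let $A$ be separating. Let $\kappa$ be a finite signed Borel measure on $M\times M$ that is invariant under $(x,y)\mapsto(y,x)$. Assume that
\begin{equation}\label{chordhyp}
\iint v_f(x)^rv_f(y)^r\,d\kappa(x,y)=0\quad\text{for all Lipschitz $f>0$.}
\end{equation}
Then $\kappa$ vanishes off the diagonal.
\end{prop}

\begin{proof}
The compactly supported distribution $t_+^{a-1}(1-t)_+^{a-1}$ on $\R$ extends analytically from $\operatorname{Re}a>0$ to all complex $a\notin\{0,-1,-2,\dots\}$. Let $\beta$ be its value at $a=-r$. It has finite order. On smooth functions that vanish on $[0,\epsilon]\cup[1-\epsilon,1]$, it acts by integration over $(0,1)$ against
\[
b(t)=(t(1-t))^{-r-1}.
\]
Write $(a)_j=a(a+1)\cdots(a+j-1)$. Euler's beta integral and analytic continuation give
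\[
\langle\beta,t^j(1-t)^{k-j}\rangle=C_k\,(-r)_j(-r)_{k-j},\qquad 0\leq j\leq k.
\]
Here $C_k$ is the square of the gamma function at $-r$, multiplied by the reciprocal gamma function at $k-2r$. It is finite and independent of $j$. Since $(1-sX)^r=\sum_j(-r)_j(sX)^j/j!$, it follows that for $X,Y\in\R$
\[
\big\langle\beta,(tX+(1-t)Y)^k\big\rangle=C_k\,\p_s^k\big[(1-sX)^r(1-sY)^r\big]\big|_{s=0}.
\]
We apply \eqref{chordhyp} to $f=1-sh$, where $h$ is any Lipschitz function and $s$ is small. Differentiating in $s$, we get
\[
\iint\big\langle\beta,(tv_h(x)+(1-t)v_h(y))^k\big\rangle\,d\kappa(x,y)=0,\qquad k\geq0 .
\]
Put $\sigma(x,y,t)=t\Phi(x)+(1-t)\Phi(y)$. Polynomials are dense in $C^\infty(\R^N)$, so
\begin{equation}\label{cyl}
\iint\big\langle\beta,F(\sigma(x,y,t))\big\rangle\,d\kappa(x,y)=0
\end{equation}
for every cylinder function $F$.

We regard $\sigma$ as a map $M\times M\times[0,1]\to\PP$. Lemma \ref{atoms} has two consequences for $x\neq y$ and $0<t<1$. First, $\sigma(x,y,t)\notin\Phi(M)$. Second, the only other triple with the same image is $(y,x,1-t)$.

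Let $D\subset M\times M$ be compact and disjoint from the diagonal. Put $T=[1/4,1/3]$ and $S=\sigma(D\times T)$. The compact sets $S$ and $\Phi(M)$ are disjoint. Hence there is a cylinder function $\chi$ that equals $1$ on $S$ and vanishes near $\Phi(M)$. Then $\chi\circ\sigma=0$ when $t$ is close to $0$ or $1$, uniformly in $(x,y)$. It follows that
\[
\mu=\sigma_*\big((\chi\circ\sigma)\,b(t)\,d\kappa\,dt\big)
\]
is a finite signed measure on $\PP$. Applying \eqref{cyl} to $\chi F$ shows that $\mu$ annihilates all cylinder functions, so $\mu=0$. The set $\sigma^{-1}(S)$ is the disjoint union of $D\times T$ and its image under $(x,y,t)\mapsto(y,x,1-t)$. By the symmetry of $\kappa$ and $b$,
\[
0=\mu(S)=2\kappa(D)\int_Tb(t)\,dt .
\]
Thus $\kappa(D)=0$. The claim follows from inner regularity.
\end{proof}

\section{Global uniqueness on manifolds}\label{S3}

A map is \emph{discrete} if all its fibres are discrete. We will use the following result of \v{C}ernavski\u{\i} \cite{Cer64} and V\"ais\"al\"a \cite{Vai66}; see also \cite[Chapter I.4]{Ric93}.

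\begin{thm*}
Let $F:X\to Y$ be a continuous, open and discrete map between $n$-manifolds without boundary. Let $B_F$ be the set of points where $F$ is not a local homeomorphism. Then $B_F$ and $F(B_F)$ have topological dimension at most $n-2$.
\end{thm*}

Recall also that a closed set of dimension at most $n-2$ in a connected $n$-manifold has a dense and connected complement.

\begin{proof}[Proof of Theorem \ref{T1}]
By Proposition \ref{expansion}, the functionals $I_1$, $I_2$, $I_3$ of the two media agree for all Lipschitz $f>0$. This is all that we use. In particular, the proof remains valid if $Q_1-Q_2$ is only assumed to be homogeneous of degree two on small positive data. We write $v_f^{(j)}$ for the harmonic functions on $M_j$.

\step{Step 1. Construction of $\Psi$.}
Take $f=1+sh$ in $I_1$ and expand in $s$. No binomial coefficient $\binom{r+1}{k}$ vanishes, because $r$ is not an integer. Hence
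\[
\int_{M_1}\big(v_h^{(1)}\big)^k\,dm_1=\int_{M_2}\big(v_h^{(2)}\big)^k\,dm_2
\]
for all Lipschitz $h$ and all $k\geq0$. The measures $(\Phi_1)_*m_1$ and $(\Phi_2)_*m_2$ therefore agree on polynomial cylinder functions, so they are equal. Their supports are $\Phi_1(M_1)$ and $\Phi_2(M_2)$, and these sets must coincide.

The map $\Phi_1$ is injective, so it is a homeomorphism onto its image. We define $\Psi=\Phi_1^{-1}\circ\Phi_2$. This is a continuous surjection $M_2\to M_1$, and
\begin{equation}\label{Psi}
\Psi_*m_2=m_1,\qquad v_f^{(2)}=v_f^{(1)}\circ\Psi,\qquad \Psi^{-1}(z)=\{z\}\quad\text{for }z\in\Gamma .
\end{equation}
The last property follows from (F1) and Lemma \ref{atoms}. It implies that $\Psi(M_2')=M_1'$.

\step{Step 2. Recovering the Green operator.}
Let $J:L^2(m_1)\to L^2(m_2)$ be the isometry $J\phi=\phi\circ\Psi$. Put
\[
d\kappa_j=G_j(x,y)\,dm_j(x)\,dm_j(y),\qquad \kappa=\kappa_1-(\Psi\times\Psi)_*\kappa_2 .
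\]
The measure $\kappa$ is finite and symmetric. By \eqref{Psi} it is absolutely continuous with respect to $m_1\otimes m_1$, so it vanishes on the diagonal. The equality of the functionals $I_2$ says that $\kappa$ satisfies \eqref{chordhyp}. Proposition \ref{chord} gives $\kappa=0$, which means that
\begin{equation}\label{compression}
J^*G_2J=G_1 .
\end{equation}

Now let $f>0$ and $v=v_f^{(1)}$, and put $w_1=G_1(v^r)$ and $w_2=G_2J(v^r)$. By \eqref{compression}, $J^*w_2=w_1$. Thus
\[
\int_{M_2}(Jv)^{r-1}w_2\,Jw_1\,dm_2=\int_{M_1}v^{r-1}w_1^2\,dm_1=\int_{M_2}(Jv)^{r-1}(Jw_1)^2\,dm_2 .
\]
Expanding the square and using the equality of the functionals $I_3$, we obtain
\[
\int_{M_2}(Jv)^{r-1}(w_2-Jw_1)^2\,dm_2=\int_{M_2}(Jv)^{r-1}w_2^2\,dm_2-\int_{M_1}v^{r-1}w_1^2\,dm_1=0 .
\]
Hence $G_2J\phi=JG_1\phi$ for $\phi=v^r$.

The closed span of these functions $\phi$ in $C(M_1)$ contains the $s$-derivatives of $(1+sv_h^{(1)})^r$ at $s=0$. It therefore contains the algebra generated by the harmonic functions. These separate the points of $M_1$, so the span is dense. We conclude that
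\begin{equation}\label{intertwine}
G_2J=JG_1 .
\end{equation}
For continuous $\phi$, both $G_2J\phi$ and $JG_1\phi$ are continuous, so they agree everywhere. Thus for every $x\in M_2'$ and every Borel set $B\subset M_1$,
\begin{equation}\label{kernels}
\int_{\Psi^{-1}(B)}G_2(x,x')\,dm_2(x')=\int_BG_1(\Psi(x),y')\,dm_1(y').
\end{equation}

\step{Step 3. The map $\Psi$ is open and has finite fibres.}
The first claim is analogous to the openness of harmonic morphisms \cite{Fug78}. Let $x\in M_2'$ and $y=\Psi(x)$, and let $N$ be a compact neighbourhood of $x$. By (F3), $G_2(x,\cdot)\leq C_N$ outside $N$. If $B\subset M_1\setminus\Psi(N)$, then \eqref{kernels} and \eqref{Psi} give
\[
\int_BG_1(y,y')\,dm_1(y')\leq C_Nm_1(B).
\]
So $G_1(y,\cdot)\leq C_N$ a.e.\ on the open set $M_1\setminus\Psi(N)$. But $G_1(y,y')\to\infty$ as $y'\to y$. Hence $\Psi(N)$ is a neighbourhood of $y$.

If instead $z\in\Gamma$ and $N\ni z$ is open in $M_2$, then $M_1\setminus\Psi(M_2\setminus N)$ is open and is contained in $\Psi(N)$. By \eqref{Psi} it contains $z$. Thus $\Psi$ is an open map.

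Next let $y\in M_1'$. Let $x_1,\dots,x_k$ be distinct points of $\Psi^{-1}(y)$, with disjoint neighbourhoods $N_i$. Put $B=B(y,\rho)$ and $S_i=N_i\cap\Psi^{-1}(B)$, and let $0<\epsilon<1$. We use \eqref{kernels} with $x=x_i$. On the left we split $\Psi^{-1}(B)$ into its part in $B(x_i,\epsilon\rho)$, the rest of $S_i$, and its part outside $N_i$. For small $\rho$, (F3) gives
\[
c\rho^ng(\rho)\leq C(\epsilon\rho)^ng(\epsilon\rho)+Cg(\epsilon\rho)\,m_2(S_i)+C_i\rho^n .
\]
Here $c>0$ and $C$ do not depend on $\epsilon$, on $k$, or on the points $x_i$. As $\rho\to0$, we have $g(\rho)\to\infty$ and $g(\epsilon\rho)/g(\rho)\to\epsilon^{2-n}$. Therefore
\[
c\leq C\epsilon^2+C\epsilon^{2-n}\liminf_{\rho\to0}\rho^{-n}m_2(S_i).
\]
Fix $\epsilon$ with $C\epsilon^2\leq c/2$. Then each lower limit is at least a constant $c'>0$ that is independent of $k$. On the other hand, $\sum_im_2(S_i)\leq m_1(B)\leq C'\rho^n$. Hence $k\leq C'/c'$, and the fibre over $y$ is finite.

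\step{Step 4. The map $\Psi$ is a homeomorphism.}
We first show that no point $x\in\p M_2$ is mapped into $M_1^\circ$. Otherwise, choose coordinates $(x',x_n)$ with $x_n\geq0$ near $x$. The map $(x',x_n)\mapsto\Psi(x',|x_n|)$ is then continuous, open and discrete from a small ball of $\R^n$ into $M_1^\circ$. It fails to be locally injective at every point of $\{x_n=0\}$. This contradicts the theorem of \v{C}ernavski\u{\i} and V\"ais\"al\"a.

Attach the collar $\Gamma^\circ\times[0,1)$ to each $M_j$ along $\Gamma^\circ$, and extend $\Psi$ by the identity on the collar. The sets
\[
X_j=M_j^\circ\cup\big(\Gamma^\circ\times[0,1)\big)
\]
are connected manifolds without boundary. By the previous paragraph and \eqref{Psi}, $O=\Psi^{-1}(X_1)$ is an open subset of $X_2$. The map $\Psi:O\to X_1$ is proper, open and discrete.

Let $Y\subset X_1$ be the image of its branch set. Then $Y$ is closed and has dimension at most $n-2$, so $X_1\setminus Y$ is dense and connected. Over $X_1\setminus Y$, the map $\Psi$ is a proper local homeomorphism, and hence a finite covering. Points of the collar have exactly one preimage. Thus every point of $X_1\setminus Y$ has exactly one preimage.

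Suppose that two distinct points of $M_2$ had the same image. By openness, the images of disjoint neighbourhoods of these points would share a nonempty open subset of $M_1$. That subset meets $M_1^\circ\setminus Y$, which is impossible. So $\Psi$ is a continuous bijection between compact manifolds, and hence a homeomorphism.

\step{Step 5. Recovering the coefficients.}
This step is in the spirit of \cite{ABtE12}. The isometry $J$ is now unitary. By \eqref{intertwine} it intertwines the self-adjoint operators $G_j^{-1}$, and hence their quadratic forms. Thus
\[
JH_1=H_2,\qquad \E_2(Ju,Jw)=\E_1(u,w)\quad\text{for }u,w\in H_1 .
\]
For bounded $u,\phi\in H_j$ we have
\[
\int_{M_j}\phi\,A_j\nabla u\cdot\nabla u\,dx=\E_j(u,\phi u)-\tfrac12\E_j(u^2,\phi).
\]
Since $J$ preserves products, it follows that for bounded $u\in H_1$
\begin{equation}\label{carre}
\frac{A_2\nabla(u\circ\Psi)\cdot\nabla(u\circ\Psi)}{q_2}=\Big(\frac{A_1\nabla u\cdot\nabla u}{q_1}\Big)\circ\Psi\qquad\text{a.e.}
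\end{equation}
By inserting cutoffs supported in $M_1'$, we see that \eqref{carre} holds for every Lipschitz function $u$ on $M_1$, with $u\circ\Psi\in H^1_{\mathrm{loc}}(M_2')$.

Take $u=d(y,\cdot)$. Then $u\circ\Psi$ is continuous, and its gradient is bounded independently of $y$. Hence $\Psi$ is Lipschitz. The same argument applies to $\Psi^{-1}$.

The identity $\Psi_*m_2=m_1$ now reads $q_2=|\det D\Psi|\,q_1\circ\Psi$, that is, $\Psi_*q_2=q_1$. Finally we apply the chain rule in \eqref{carre}, taking for $u$ the local coordinate functions and their pairwise sums. This gives
\[
\frac{D\Psi\,A_2\,D\Psi^T}{q_2}=\frac{A_1}{q_1}\circ\Psi\qquad\text{a.e.},
\]
and so $\Psi_*A_2=A_1$.
\end{proof}

\begin{rmk}
The same proof covers $0<r<1$ with $r\neq1/3$, provided that $Q_1(f)=Q_2(f)$ for all Lipschitz $f>0$. One lets $\tau\to\infty$ in Proposition \ref{expansion}. At $r=1/3$ the coefficient of $I_3$ vanishes.
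\end{rmk}

\section{Separating conductivities}\label{Sec4}\label{S4}

Fix an arbitrary conductivity $A$. We first perturb the linear equation by potentials $V\in C_+(M)$. For $\phi\in C(M)$ of small norm,
\[
v_f^{V+\phi}=(I+G_V\phi)^{-1}v_f^V ,
\]
where $\phi$ acts by multiplication. Hence $V\mapsto v_f^V$ is a real-analytic map $C_+(M)\to C(M)$. Its derivative in the direction $\phi$ is $-G_V(\phi v_f^V)$.

Without unique continuation, it is not even clear that the solutions span an infinite-dimensional space on a given open set. We begin by showing that this is true for generic $V$. The argument is modelled on the relation between ranks and disjoint paths in resistor networks \cite{CIM98}.

\begin{lem}\label{rank}
There is a dense set of $V\in C_+(M)$ with the following property. For every nonempty open set $U\subset M^\circ$, the restrictions $v_f^V|_U$ span an infinite-dimensional space.
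\end{lem}

\begin{proof}
Fix $U$ and $N$. The span has dimension at least $N$ exactly when some determinant $\det(v_{f_i}^V(y_j))_{i,j\leq N}$ with $y_j\in U$ is nonzero. This is an open condition on $V$. By Baire's theorem, applied with $U$ in a countable base, it suffices to show that the condition is dense.

Let $V_0\in C_+(M)$. Choose an embedded arc from a point of $\Gamma^\circ$ to a point of $U$ that is transversal to $\p M$ and otherwise lies in $M^\circ$. Since $n\geq2$, thickening parallel copies of the arc gives relatively open sets $T_1,\dots,T_N\subset M$ with pairwise disjoint closures. Each $T_i$ meets both $\Gamma^\circ$ and $U$, and $T_i\cap M^\circ$ is connected. Choose $y_i\in T_i\cap U$. Choose also Lipschitz functions $f_i\geq0$ on $M$, with compact support in $T_i$, that do not vanish identically on $\Gamma$. Put
\[
\chi=d\Big(\cdot\,,\bigcup_jT_j\Big),\qquad v_i^s=v_{f_i}^{V_0+s\chi},\qquad s\geq0 .
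\]

We have $0\leq v_i^s\leq\max f_i$. Since $v_i^s$ minimizes the energy and $\chi f_i=0$,
\[
\E_{V_0}(v_i^s,v_i^s)+s\int_M\chi\,(v_i^s)^2\,dx\leq\E_{V_0}(f_i,f_i).
\]
Along a sequence $s\to\infty$, the functions $v_i^s$ therefore converge weakly in $H^1(M)$ to a limit $v_i\geq0$. The limit has trace $f_i$ on $\Gamma$ and vanishes a.e.\ outside $\bigcup_j\ol{T_j}$. In each set $T_j\cap M^\circ$ the potential is $V_0$ for all $s$. So the convergence is locally uniform there, and $v_i$ solves the equation with potential $V_0$ there.

Because of its trace, $v_i$ is not identically zero in $T_i$. Harnack's inequality gives $v_i(y_i)>0$.

Let $j\neq i$, and let $\psi$ be equal to $v_i$ on $\ol{T_j}$ and to zero elsewhere. It is the product of $v_i$ and a Lipschitz cutoff that vanishes on $T_i$, so $\psi\in H$. Since $\chi\psi=0$, we have $\E_{V_0}(v_i^s,\psi)=0$. In the limit this becomes $\E_{V_0}(\psi,\psi)=0$. Thus $v_i(y_j)=0$.

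It follows that $\det(v_i^s(y_j))\neq0$ for some large $s$. The determinant is a real-analytic function of $s\in[0,\infty)$. It is therefore nonzero for all sufficiently small $s>0$. This proves the density.
\end{proof}

The next proof uses a dimension count of the kind familiar from embedding theorems for fractal sets \cite{SYC91}.

\begin{prop}[Generic separation]\label{generic}
Let $\mathcal R$ be the set of $V\in C_+(M)$ such that the functionals $f\mapsto v_f^V(x_i)$ are linearly independent for any four distinct points $x_1,\dots,x_4\in M'$. Then $\mathcal R$ is a dense $G_\delta$ subset of $C_+(M)$.
\end{prop}

\begin{proof}
For $\delta>0$, let $\Theta_\delta$ be the compact set of all $\theta=(x_1,\dots,x_4,a)\in M^4\times\R^4$ such that
\[
|a|=1,\qquad d(x_i,\Gamma)\geq\delta,\qquad d(x_i,x_j)\geq\delta\quad\text{for }i\neq j .
\]
Write $\ell_\theta(v)=\sum_ia_iv(x_i)$, and let
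\[
Z_\delta=\big\{V\in C_+(M):\text{there is $\theta\in\Theta_\delta$ with $\ell_\theta(v_f^V)=0$ for all $f$}\big\}.
\]
By the compactness of $\Theta_\delta$, this set is closed. The complement of $\mathcal R$ is $\bigcup_kZ_{1/k}$. So it is enough to show that $Z_\delta$ has empty interior. For this it suffices to prove that no potential $V_0$ given by Lemma \ref{rank} is an interior point of $Z_\delta$.

Let $\alpha$ be the H\"older exponent in (F2) on the set $\{d(\cdot,\Gamma)\geq\delta\}$, and fix an integer $N>(4n+4)/\alpha$. Let $\theta_0=(x_1,\dots,x_4,a)\in\Theta_\delta$, and put
\[
w=\sum_ia_iG_{V_0}(x_i,\cdot).
\]
By (F3) and Lemma \ref{gauge}(b), $w$ is continuous in $M'$ away from the $x_i$, and it is unbounded near each $x_i$ with $a_i\neq0$. Hence $w$ is continuous and nowhere zero on some nonempty open set $U\subset M^\circ$.

By the choice of $V_0$, there are $f_1,\dots,f_N$ such that the functions $wv_{f_k}^{V_0}$ are linearly independent on $U$. We may then choose $\phi_1,\dots,\phi_N\in C_c(U)$ with
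\[
\int_M\phi_l\,w\,v_{f_k}^{V_0}\,dx=\delta_{kl}.
\]
For $e\in\R^N$ write $\phi_e=\sum_le_l\phi_l$, and define
\[
F(V,\theta)=\big(\ell_\theta(v_{f_k}^V)\big)_{k=1}^N\in\R^N .
\]
The derivative of $e\mapsto F(V+\phi_e,\theta)$ at $e=0$ is continuous in $(V,\theta)$, and it equals $-I$ at $(V_0,\theta_0)$. So there are a bounded convex open neighbourhood $\mathcal O\subset C_+(M)$ of $V_0$ and a compact neighbourhood $\Theta'$ of $\theta_0$ in $\Theta_\delta$ such that
\[
|F(V+\phi_e,\theta)-F(V+\phi_{e'},\theta)|\geq\tfrac12|e-e'|
\]
whenever $\theta\in\Theta'$ and both potentials lie in $\mathcal O$. By \eqref{vV} and (F2), we also have
\[
|F(V,\theta)-F(V,\theta')|\leq C\operatorname{dist}(\theta,\theta')^\alpha\qquad\text{for }V\in\mathcal O,\ \theta,\theta'\in\Theta' .
\]

Consider the relatively closed subset
\[
Z'=\{V\in\mathcal O:F(V,\theta)=0\text{ for some }\theta\in\Theta'\}
\]
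of $\mathcal O$, and fix $V\in\mathcal O$. Suppose that $V+\phi_e$ and $V+\phi_{e'}$ lie in $Z'$, with corresponding parameters $\theta$ and $\theta'$. The two estimates above give
\[
|e-e'|\leq2C\operatorname{dist}(\theta,\theta')^\alpha .
\]
Thus $\{e:V+\phi_e\in Z'\}$ is the image of a subset of $\Theta'$ under an $\alpha$-H\"older map. Its Hausdorff dimension is at most $(4n+4)/\alpha<N$, so it contains no neighbourhood of $0$. Hence $Z'$ is nowhere dense in $\mathcal O$.

Finitely many of the sets $\Theta'$ cover $\Theta_\delta$. In the intersection of the corresponding neighbourhoods $\mathcal O$, the set $Z_\delta$ is contained in a finite union of nowhere dense sets. So $V_0$ is not an interior point of $Z_\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(1) Let $V\in\mathcal R$ and $c=v_1^V$. By Lemma \ref{gauge}(a), the conductivity $c^2A$ is separating. The set $\mathcal R$ contains potentials of arbitrarily small norm, so $c$ can be taken arbitrarily close to $1$. This proves the density.

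For fixed $\delta$, consider the set of conductivities for which some $\ell_\theta$ with $\theta\in\Theta_\delta$ annihilates all harmonic functions. This set is relatively closed for the $L^\infty$ norm. Indeed, if $A_k\to A$ in $L^\infty$, then the corresponding harmonic functions with boundary value $f$ converge in $H^1(M)$. By (F2) they converge uniformly on compact subsets of $M'$, and $\Theta_\delta$ is compact. So the separating conductivities form a $G_\delta$ set.

(2) Suppose that $\sum_ia_i\omega^{x_i}=0$ for distinct points $x_i\in M'$, and put $w=\sum_ia_iG(x_i,\cdot)$. Let $X=M^\circ\cup(\Gamma^\circ\times[0,1))$, as in Step 4 of Section \ref{S3}. Extend $A$ to a locally uniformly elliptic field on $X$, locally Lipschitz if $A$ is Lipschitz. Extend $w$ by zero to the collar.

By (F4), $w$ is a weak solution of $\Div(A\nabla w)=0$ in the connected set $X\setminus\{x_1,\dots,x_4\}$, and it vanishes on an open subset. Such a solution vanishes identically if $A$ is locally Lipschitz \cite{AKS62}, or if $n=2$ \cite{Ale12}. By (F3), $w$ is unbounded near $x_i$ unless $a_i=0$. Hence all the $a_i$ vanish.
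\end{proof}

\section{Global uniqueness in Euclidean space}\label{S5}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\Psi:\ol\Omega\to\ol\Omega$ be the map given by Theorem \ref{T1}. Both conductivities are scalar, so $D\Psi\,D\Psi^T$ is a positive multiple of the identity matrix a.e.

Choose a ball $B$ centred at a point of $\Gamma^\circ$ with $B\cap\p\Omega\subset\Gamma$. Extend $\Psi|_\Omega$ by the identity to $B\setminus\Omega$. The result is a locally bi-Lipschitz homeomorphism of the domain $\Omega\cup B$. Its Jacobian has constant sign, and its differential is conformal a.e. It is therefore $1$-quasiconformal. Such a map is holomorphic if $n=2$, and it is a M\"obius transformation if $n\geq3$ \cite{Geh62,Res67}. In both cases it is real-analytic. Since it is the identity on an open set, it is the identity everywhere. Hence $\gamma_1=\gamma_2$ and $q_1=q_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
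Let $\mathcal R$ be the set given by Proposition \ref{generic} for $A=A_1$. For $V_1\in\mathcal R$, the conductivity $c_1^2A_1$ is separating by Lemma \ref{gauge}(a). By Lemma \ref{gauge}(c) and \eqref{data}, the powers of the two media $(c_j^2A_j,c_j^{r+1}q_j)$ differ, on small positive data, by a function homogeneous of degree two. As noted at the start of the proof of Theorem \ref{T1}, this is enough for that proof. We obtain (1).

In the situation of (2), the proof of Theorem \ref{T3} shows that $\Psi$ is the identity. Thus $c_1^{r+1}q_1=c_2^{r+1}q_2$ and $c_1^2\gamma_1=c_2^2\gamma_2$. Since $q_1=q_2$, we get $c_1=c_2$, and then $\gamma_1=\gamma_2$. Finally,
\[
V_1c_1=\Div(\gamma_1\nabla c_1)=\Div(\gamma_2\nabla c_2)=V_2c_2
\]
in the sense of distributions. As $c_1=c_2>0$, this gives $V_1=V_2$.
\end{proof}

\end{document}
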